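\documentclass{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\us}{\underline{s}}
\newcommand{\ut}{\underline{t}}
\newcommand{\ur}{\underline{r}}
\newcommand{\um}{\underline{m}}
\newcommand{\ad}{\operatorname{ad}}

\title{The algebra of regularized p-adic iterated sums and its size}
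\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\"{U}nver showed that the algebra $\cZ$ of p-adic multi-zeta values lies in an algebra $\cP$ of regularized series. We identify $\cP$ with the algebra of p-adic iterated integrals from $0$ to $\infty$ on $\mathbb{G}_m\setminus\mu_p$, and $\cZ$ with the span of the series that carry no congruence condition. We then prove, for every $p$ and without any hypothesis, that the inclusion is strict in all large weights, with exponentially large codimension. The same series show that the dimension of the space of 2-adic multi-zeta values grows exponentially with the weight. The main results are Theorems \ref{thmP}, \ref{thmZ}, \ref{thmsize} and \ref{thmtwo}.
\end{abstract}

\maketitle

\section{Introduction}

A real multi-zeta value can be written either as a series
$$
\sum_{0<n_1<\cdots<n_k}\frac{1}{n_1^{s_1}\cdots n_k^{s_k}}
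$$
or as an iterated integral on $\mathbb{P}^1\setminus\{0,1,\infty\}$. Only the integral has an immediate p-adic meaning, through the crystalline frobenius \cite{DG}, \cite{U1} or through Coleman integration \cite{F1}. Both definitions give the same $\Q$-space $\cZ_w\subseteq\Q_p$ in each weight $w$ \cite[Theorem 2.8]{F2}. The theory of mixed Tate motives \cite{DG}, \cite{Ya} gives
\begin{equation}\label{upper}
\dim\cZ_w\leq d_w,\qquad\text{where}\quad\sum d_wt^w=\frac{1-t^2}{1-t^2-t^3},
\end{equation}
and equality is expected. The numbers $d_w$ grow like $\theta^w$, where $\theta=1.3247\ldots$ is the real root of $\theta^3=\theta+1$. The lower bounds for $\dim\sum_{j\leq w}\cZ_j$ that we know of in the literature, due to Sprang \cite{Sp} and Lai \cite{L}, are of order $\log w$.

With such questions in mind, \"{U}nver \cite{U2} imposed congruence conditions modulo $p$ on the $n_i$, truncated the series and regularized its p-adic limit. He proved that the algebra $\cP$ of these limits contains $\cZ:=\sum\cZ_w$ \cite[Theorem 3.0.27]{U2}, and later extended this to roots of unity of order prime to $p$ \cite{U3}. Other series for p-adic multi-zeta values were given by Jarossay \cite{J1} and by Furusho and Jarossay \cite{FJ}. Here we ask what $\cP$ is, how far the inclusion is from an equality, and whether the series do yield linear independence.

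In \textsection 2 we recall the regularization and define the part $\cP_w$ of weight $w$. In \textsection 3 we express each regularized sum as a single coefficient of a frobenius residue (Proposition \ref{closed}). We deduce that $\cP_w$ is exactly the span of the p-adic iterated integrals of length $w$ from $0$ to $\infty$ on $\mathbb{G}_m\setminus\mu_p$ (Theorem \ref{thmP}), and that $\cZ_w$ is exactly the span of the regularized sums without congruence conditions (Theorem \ref{thmZ}). For the latter sums, Proposition \ref{closed} is a form of the main formula of Jarossay \cite{J1}, who also studied a frobenius at levels divisible by $p$ \cite{J2}. Given that formula, Theorem \ref{thmZ} is the p-adic version of Yasuda's theorem on symmetric multi-zeta values \cite{Ys}, reproved in \cite{K} and \cite{Se}; we include a short direct proof.

The main step is in \textsection 4. We prove in Theorem \ref{thmsize} that, with an absolute constant $c>0$,
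$$
\dim\cP_w\geq c\,w^{-3}(p+1)^{w/3-3}\qquad(w\geq5).
$$
Since $3^{1/3}>\theta$, it follows that $\cZ_w\neq\cP_w$ for every prime $p$ and every $w$ beyond an absolute bound, and that $\dim\cZ_w/\dim\cP_w$ tends to $0$ exponentially. The proof compares the real and the p-adic size of a determinant of moments. Determinants of moments were used for irrationality by Zudilin \cite{Zu}. Our non-vanishing argument starts from a difference version of Shidlovskii's lemma, a lemma which plays a similar role in Fischler's work on odd zeta values \cite{Fi}.

In \textsection 5 we apply the method to $\cZ$ itself, and prove in Theorem \ref{thmtwo} that
$$
\dim\cZ_w\geq c\,w^{-2}\theta^{w/3}\qquad(p=2,\ w\geq5).
$$
Up to the factor $cw^{-2}$, this is the cube root of the expected dimension. For this we prove a 2-adic analogue of Murakami's theorem that iterated sums over odd integers with all exponents at least $2$ are combinations of multi-zeta values \cite{M}, \cite{CHS}.

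Two questions remain open. We have no exponential lower bound for $\cZ_w$ when $p$ is odd. Also, the spaces of different weights are not known to be independent, so our results do not imply that $\cZ\neq\cP$ when all weights are taken together.

\section{Iterated sums}

Fix a prime $p$. An {\it index} is a word $u=(s_1,m_1)\cdots(s_k,m_k)$, also written $(\us;\um)$, with $s_i\geq1$ and $0\leq m_i<p$. Its weight is $w(u):=w(\us):=\sum s_i$. We call it {\it admissible} if $k\geq1$ and $m_1\neq0$. Put
$$
\sigma_u(n)=\sigma(\us;\um)(n):=\sum_{\substack{0<n_1<\cdots<n_k<n\\ n_i\equiv m_i\ (p)}}\frac{1}{n_1^{s_1}\cdots n_k^{s_k}},
$$
with $\sigma_\emptyset:=1$, and let $\gamma_u(n):=\sigma_u(n+1)-\sigma_u(n)$. We write $\sigma_p(\us):=\sigma(\us;\underline{0})$, and $\sigma(\us):=\sum_{\um}\sigma(\us;\um)$ for the sum without congruence conditions.

We extend the notation linearly in $u$. Then $\sigma_u\sigma_v=\sigma_{u*v}$, where $*$ is the quasi-shuffle product: two letters $(s,m)$ and $(s',m')$ may merge, into $(s+s',m)$, only when $m=m'$. Let $\cA_w$ be the $\Q$-span of the $\sigma_u$ of weight $w$. A subscript such as $\leq w$ will denote a sum over weights.

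Let $\cO$ be the ring of power series over $\Q_p$ that converge on the open unit disc. A function of $n\geq1$ is {\it analytic} if on each class $m$ modulo $p$ it is given by an element of $\cO$ evaluated at $n-m$. Such a function extends continuously to $\Z_p$. Write $f^+(n):=f(n+p)$ and $\delta f:=f^+-f$. The Bernoulli polynomials satisfy
\begin{equation}\label{bern}
\delta\Big(\frac{p^jB_{j+1}(n/p)}{j+1}\Big)=n^j,
\end{equation}
and the polynomial in parentheses is bounded by $p^2(j+1)r^{j+1}$ on $|n|\leq r$, for $r\geq|p|$. Hence partial sums of analytic functions are analytic.

As functions on the positive multiples of $p$, the $\sigma_p(\ut)$ are linearly independent over $\cO$ \cite[Proposition 2.0.3]{U2}. Let $\cO_\sigma:=\bigoplus_{\ut}\cO\sigma_p(\ut)$. Write $\ut'\leq\ut$ if $\ut'$ is obtained from $\ut$ by deleting and decreasing entries.

\begin{lemma}\label{sum}
Let $F(n,l)$ be a power series that converges for $|n|,|l|<1$, and let $s\geq0$. Then, for $p|n$,
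$$
\sum_{0<l<n,\ p|l}F(n,l)\,l^{-s}\sigma_p(\ut)(l)
$$
is an $\cO$-linear combination of the $\sigma_p(\ut')$ with $\ut'\leq(\ut,s)$. Here $(\ut,0)$ means $\ut$.
\end{lemma}

\begin{proof}
Write $Fl^{-s}=\sum_{i=1}^sF_i(n)l^{-i}+F_0(n,l)$, with $F_0$ a power series. The polar terms give $\sum F_i\,\sigma_p(\ut,i)$. By (\ref{bern}) there is a series $Q(n,l)$, convergent on the same domain, with $Q(n,l+p)-Q(n,l)=F_0$ and $Q(n,p)=0$. If $\ut$ is empty, $F_0$ contributes $Q(n,n)$. If $\ut=(\ut'',t)$, summation by parts shows that it contributes
$$
Q(n,n)\sigma_p(\ut)(n)-\sum_{0<l<n,\ p|l}Q(n,l+p)\,l^{-t}\sigma_p(\ut'')(l).
$$
We conclude by induction on the length of $\ut$.
\end{proof}

For $v=(\us;\um)$ let $\rho_v(n):=\prod(n+m_i)^{-s_i}$ if the $m_i$ are strictly increasing, and $\rho_v:=0$ otherwise; in particular $\rho_\emptyset=1$. For $p|n$ we have
\begin{equation}\label{step}
\sigma_u^+=\sum_{u=vv'}\rho_{v'}\sigma_v.
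\end{equation}
By Lemma \ref{sum} and induction, on the multiples of $p$,
\begin{equation}\label{expand}
\sigma_u=\sum_{\ut\leq\us^0}f_{u,\ut}\,\sigma_p(\ut),\qquad f_{u,\ut}\in\cO,
\end{equation}
where $\us^0$ is the sequence of those $s_i$ for which $m_i=0$.

\begin{definition}
Let $\fr:\cO_\sigma\to\cO$ take the coefficient of $\sigma_p(\emptyset)$, and let $[f]_i$ be the coefficient of $n^i$ in $\fr(f)$. The {\it regularized sums} of \cite{U2} are the numbers $\underline{\sigma}(\us;\um):=[\sigma(\us;\um)]_0$. We let $\cP_w$ be the $\Q$-span of those of weight $w$, and $\cP:=\sum\cP_w$. We also put $\underline{\sigma}(\us):=[\sigma(\us)]_0$.
\end{definition}

The $\sigma_p(\ut)$ with $\ut\neq\emptyset$ span an ideal. So $\fr$ is a ring homomorphism, and $\cP_a\cP_b\subseteq\cP_{a+b}$.

A {\it quasi-polynomial} of degree at most $K$ is a function $P$ such that $P(px+m)=\sum_{j\leq K}c_{m,j}\binom{x}{j}$ for $0\leq m<p$, with rational {\it coefficients} $c_{m,j}$. Put $\mathfrak{d}_K:=p^{2K}\operatorname{lcm}(1,\ldots,K)$. Then $\mathfrak{d}_K\leq p^{4K}$.

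\begin{lemma}\label{denom}
Let $P$ have degree less than $K$ and integer coefficients of absolute value at most $X$. Then
$$
\sum_{0<l<n}P(l)\sigma_u(l)=\sum_{w(v)\leq w(u)}P_v(n)\sigma_v(n),
$$
where the $P_v$ are quasi-polynomials of degree at most $K$. Their coefficients lie in $\mathfrak{d}_K^{-w(u)}\Z$ and have absolute value at most $X(2K)^C$, with $C$ depending only on $p$ and $u$.
\end{lemma}

\begin{proof}
Both $Q(n):=\sum_{0<l<n}P(l)$ and $Q(n+1)$ have degree at most $K$ and integer coefficients of size $O(X)$. This settles the case $u=\emptyset$. For $u=u'(s,m)$ the sum equals
$$
Q(n)\sigma_u(n)-\sum_{0<l<n,\ l\equiv m}Q(l+1)\,l^{-s}\sigma_{u'}(l).
$$
Write $l=p(x+c)$ with $c=m/p$, and divide $Q(l+1)$ by $l$ with remainder, $s$ times in succession. The division of $\binom{x}{j}$ by $x+c$ is given by the coefficient of $z^j$ in
$$
\frac{(1+z)^x}{x+c}=\frac{(1+z)^{-c}}{x+c}+(1+z)^{-c}\int_0^z(1+z)^{c-1}(1+z)^x\,dz.
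$$
The $j$-th coefficients of $(1+z)^{-c}$ and $(1+z)^{c-1}$ lie in $p^{-2j}\Z\cap[-1,1]$. So each division by $l$ multiplies the common denominator by $\mathfrak{d}_K$ and the size by $O(K^2)$. The remainders give multiples of $\sigma_{u'(i,m)}$ with $i\leq s$. The quotient has degree less than $K$, and we apply induction to it.
\end{proof}

\begin{remark}
In \cite{U2} the exponents $s_i$ may also be $0$. By Lemma \ref{denom} and division with remainder, such a sum of weight $w$ is a combination of the $\sigma_v$ with $w(v)\leq w$, with quasi-polynomial coefficients. So our $\cP$ and $\cP_{\leq w}$ are those of \cite{U2}.
\end{remark}

Finally, (\ref{bern}) gives
\begin{equation}\label{beta}
\beta_s:=p\,[\sigma(s;1)]_1=\sum_{j\geq0}\binom{-s}{j}p^jB_j\in\Z_p.
\end{equation}
If $s$ is even then $\beta_s\equiv1\pmod p$, so $\beta_s\neq0$.

\section{p-adic multi-zeta values}

Let $\omega_0:=dz/z$, $\omega_1:=dz/(z-1)$ and $\eta_j:=z^{j-1}dz/(1-z^p)$ for $1\leq j\leq p$. Then $\omega_0,\eta_1,\ldots,\eta_p$ is a $\Q$-basis of the logarithmic forms on $\mathbb{G}_m\setminus\mu_p$, and $\sum\eta_j=-\omega_1$. Let $U\subset\mathbb{P}^1$ be the complement of the disc $|z-1|<1$. This disc contains $\mu_p$.

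We use power series in non-commuting variables $x$ and $y_j$, $j\in\Z/p$, and write $F[W]$ for the coefficient of a word $W$, of length $|W|$. We give $x$ the degree $0$ and $y_j$ the degree $j\in\Z/p$. To an index $u$ we attach the word
$$
W_u:=x^{s_k-1}y_{m_k-m_{k-1}}\cdots x^{s_2-1}y_{m_2-m_1}x^{s_1-1}y_{m_1}.
$$
The next construction adapts the inductive procedure of \cite{U2} and \cite{U3} to $\mathbb{G}_m\setminus\mu_p$.

\begin{proposition}\label{gauge}
There are a series $E$ of degree $0$ without constant term, and a series $\fG=\sum_{n\geq0}G(n)z^n$ with $G(0)=1$, such that every $G(n)[W]$ is an analytic function of $n\geq1$ and
\begin{equation}\label{diff}
d\fG=(x\fG-\fG x)\,\omega_0+\sum_jy_j\fG\,\eta_j-\fG E\,\eta_p.
\end{equation}
The coefficients of $\fG$ are overconvergent on $U$. If $\Sigma(n):=\sum_{0\leq l<n}G(l)$, then $\Gamma:=\fG(\infty)=\lim_{n\to0}\Sigma(n)$, and
\begin{equation}\label{res}
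\Gamma(x-E)=(x-y_0)\Gamma.
\end{equation}
\end{proposition}

\begin{proof}
Let $\operatorname{pr}_n$ be the projection onto the words of degree $n$. It is enough to solve
\begin{equation}\label{rec}
(n-\ad_x)G(n)=\operatorname{pr}_n\Big(\sum_jy_j\Sigma(n)-\Sigma(n)E\Big)\qquad(n\geq1).
\end{equation}
Indeed, $G(n)$ then has degree $n$, and (\ref{rec}) is the coefficient of $z^n\omega_0$ in (\ref{diff}).

We use induction on $|W|$, starting from $\Sigma[\emptyset]=1$. On the class of $\deg W$ the equation reads $nG(n)[W]=K(n)-E[W]$, where $K$ is analytic and is determined by shorter words. On the other classes $G(n)[W]=0$. Put $E[W]:=K(0)$ if $\deg W=0$, and $E[W]:=0$ otherwise. In both cases $G[W]$ is analytic.

Write $G(n)[W]=\sum_kc_k\binom{n-1}{k}$. The Mahler coefficients $c_k$ of a locally analytic function decrease geometrically \cite{A}. For $W\neq\emptyset$ we have $\fG[W]=\sum c_k(z/(1-z))^{k+1}$. So $\fG$ is overconvergent, and $\fG(\infty)=1-\lim_{n\to0}G(n)$. Letting $n\to0$ in $\Sigma(n+1)=\Sigma(n)+G(n)$ shows that this is $\lim\Sigma(n)$. Letting $n\to0$ in (\ref{rec}) gives (\ref{res}).
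\end{proof}

Let $\cH_w$ be the $\Q$-span of the products of coefficients of $\Gamma$ of total length $w$. By (\ref{res}), $E$ is $y_0$ plus longer words, and $E[W]\in\cH_{|W|-1}$.

\begin{lemma}\label{lead}
If $|W|=w\geq1$ then $\Sigma[W]\in\sum_{j<w}\cH_j\cA_{w-j}$. If $u$ is admissible of weight $w$ then $\Sigma[W_u]\in\sigma_u+\sum_{0<j<w}\cH_j\cA_{w-j}$.
\end{lemma}

\begin{proof}
Restricting $\sigma_v$ or $\gamma_v$ to a class modulo $p$ and dividing by $n$ gives either $0$ or some $\gamma_{v'}$ with $w(v')=w(v)+1$. By (\ref{rec}) and induction, $G[W]$ is therefore a sum of terms $\xi\gamma_v$ with $v\neq\emptyset$ and $\xi\in\cH_{w-w(v)}$. The terms with $w(v)=w$ are obtained by replacing $E$ with $y_0$ in (\ref{rec}). For admissible $u$ the word $W_u$ ends with neither $x$ nor $y_0$. So $Gx$ and $\Sigma y_0$ do not contribute to $W_u$ or its right factors, and what remains is the recursion for $\gamma_u$.
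\end{proof}

Put $E_\emptyset:=1$ and $E_{(\ut,j)}:=\ad_x^{j-1}(EE_{\ut})$.

\begin{proposition}\label{closed}
For $u\neq\emptyset$ the coefficients in (\ref{expand}) are
$$
f_{u,\ut}(n)=\sum_{i\geq0}(EE_{\ut})[x^iy_{-m_k}W_u]\,n^i.
$$
In particular $\underline{\sigma}(\us;\um)=E[y_{-m_k}W_u]$, and $[\sigma_u]_i\in\cH_{w(u)+i}$.
\end{proposition}

\begin{proof}
Let $L=\sum L_nz^nz^x$ and $L^\flat=\sum L^\flat_nz^nz^x$, with $L_0=L_0^\flat=1$, be the formal solutions of
$$
dL=\Big(x\omega_0+\sum y_j\eta_j\Big)L,\qquad dL^\flat=(x\omega_0+E\eta_p)L^\flat.
$$
We have $L^\flat_n=0$ unless $p|n$. For positive multiples $n$ of $p$, the recursions for the coefficients give
$$
L_n[x^iy_{-m_k}W_u]=\frac{\sigma_u(n)}{n^{i+1}},\qquad
L_n^\flat=\sum_{\ut}\sum_{j\geq1}\frac{\sigma_p(\ut)(n)}{n^j}E_{(\ut,j)}.
$$
By (\ref{diff}), $L=\fG L^\flat$. Hence
$$
L_n-L_n^\flat=G(n)+\sum_{0<l<n,\ p|l}G(n-l)L^\flat_l.
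$$
By Lemma \ref{sum} the right hand side has coefficients in $\cO_\sigma$. So $n^{-1}\sigma_p(\ut)$ occurs with the same coefficient in $L_n$ and in $L^\flat_n$, which is the formula.
\end{proof}

Coleman integration \cite{C} continues $L$ to $U\setminus\{0,\infty\}$. Near $\infty$ we have $L=(1+O(1/z))z^{x-y_0}\Psi$ for a constant group-like series $\Psi$. Its coefficients are, by definition, the regularized p-adic iterated integrals of $\omega_0,\eta_1,\ldots,\eta_p$ from $0$ to $\infty$. Let $\mathcal{I}_w$ be the $\Q$-span of those of length $w$. We denote by $F\mapsto F^\circ$ the substitution $x\mapsto pe_0$, $y_j\mapsto-pe_1$.

\begin{theorem}\label{thmP}
For every $w$ we have $\cP_w=\cH_w=\mathcal{I}_w$.
\end{theorem}

\begin{proof}
Proposition \ref{closed} gives $\cP_w\subseteq\cH_w$. Since $\Sigma[W]$ is analytic, $\Gamma[W]=[\Sigma[W]]_0$. By Lemma \ref{lead} this lies in $\sum_{j<w}\cH_j\cP_{w-j}$. So $\cH_w\subseteq\cP_w$ by induction.

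Let $\Lambda(z;e_0,e_1)$ be the Coleman solution of $d\Lambda=(e_0\omega_0+e_1\omega_1)\Lambda$ that is asymptotic to $z^{e_0}$ at $0$, and let $\Theta(e_0,e_1)$ be its regularized value at $\infty$. The Coleman function $\fG(z)\Lambda(z^p;x/p,-E/p)$ agrees with $L$ near $0$, and so everywhere. Also $L^\circ=\Lambda(z;pe_0,pe_1)$. Therefore
$$
\Psi=\Gamma\,\Theta(x/p,-E/p),\qquad
\Psi^\circ=\Theta(pe_0,pe_1)=\Gamma^\circ\,\Theta(e_0,-E^\circ/p).
$$
The last equality and induction give $(p^w-1)\Theta[W]\in\cH_w$ for $|W|=w$. The first then gives $\mathcal{I}_w\subseteq\cH_w$. Conversely, $\Theta[W]\in\mathcal{I}_w$ by the middle equality, and $\mathcal{I}_a\mathcal{I}_b\subseteq\mathcal{I}_{a+b}$. So the first equality gives $\Gamma[W]\in\mathcal{I}_w$ by induction.
\end{proof}

We now recall what we need from \cite{U1}; see also \cite[(3.0.3)]{U2}. There is a group-like series $g$ in $e_0,e_1$, with $g[e_0]=g[e_1]=0$, whose coefficients of length $w$ span $\cZ_w$. There is also a series $\mathfrak{g}$ of rigid analytic functions on $U$, with $\mathfrak{g}(0)=1$ and
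\begin{equation}\label{unver}
d\mathfrak{g}=p(e_0\mathfrak{g}-\mathfrak{g}e_0)\,\omega_0-pe_1\mathfrak{g}\,\eta_p-p\,\mathfrak{g}\,g^{-1}e_1g\,\omega_1.
\end{equation}
Let $\alpha$ be the automorphism $e_0\mapsto e_0$, $e_1\mapsto g^{-1}e_1g$, and put $\bar g:=\alpha^{-1}(g^{-1})$. This series is group-like, and for $|W|=w\geq1$ we have $\bar g[W]\equiv-g[W]$ modulo $\sum_{0<j<w}\cZ_j\cZ_{w-j}$.

\begin{lemma}\label{levelone}
We have $E^\circ=-p\,\bar g^{-1}e_1\bar g$. Consequently
\begin{equation}\label{sym}
\underline{\sigma}(\us)=(-1)^kp^{-w(\us)}(\bar g^{-1}e_1\bar g)[e_1e_0^{s_k-1}e_1\cdots e_0^{s_1-1}e_1].
\end{equation}
Moreover $\sigma(\us)=\sum_{\ut\leq\us}f_{\us,\ut}\,\sigma_p(\ut)$, where $f_{\us,\us}=1$ and the coefficient of $n^i$ in $f_{\us,\ut}$ lies in $\cZ_{w(\us)-w(\ut)+i}$.
\end{lemma}

\begin{proof}
By (\ref{diff}) and (\ref{unver}), the pairs $(F,C)=(\alpha(\fG^\circ),\alpha(E^\circ))$ and $(\mathfrak{g}^{-1},-pe_1)$ both satisfy $F(0)=1$ and
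$$
dF=p(e_0F-Fe_0)\,\omega_0+pg^{-1}e_1gF\,\omega_1-FC\,\eta_p.
$$
For a shortest word on which the pairs differ, the differences $F'$ and $C'$ of the coefficients would satisfy $dF'=-C'\eta_p$. The residue at $\infty$ gives $C'=0$, and then $F'=0$. So the pairs are equal, which proves the first statement. The rest follows by summing (\ref{expand}) and Proposition \ref{closed} over $\um$, since $EE_{\ut}$ has degree $0$.
\end{proof}

\begin{theorem}\label{thmZ}
The space $\cZ_w$ is the $\Q$-span of the $\underline{\sigma}(\us)$ with $w(\us)=w$. In particular $\cZ_w\subseteq\cP_w$.
\end{theorem}

\begin{proof}
The span is contained in $\cZ_w$ by (\ref{sym}). For the converse, note that (\ref{res}) gives
\begin{equation}\label{special}
\Gamma^\circ(e_0+\bar g^{-1}e_1\bar g)=(e_0+e_1)\Gamma^\circ.
\end{equation}
In length $w\geq1$ only the multiples of $(e_0+e_1)^w$ commute with $e_0+e_1$, and $\Gamma^\circ[e_0^w]=0$ by (\ref{rec}). So (\ref{special}) shows by induction that $\Gamma^\circ[W]\in\cZ_{|W|}$.

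We use induction on $w$. As $\cZ_1=0$, we may assume $w\geq2$. Let $\lambda:\cZ_w\to\Q$ be a linear form that vanishes on the $\underline{\sigma}(\us)$. By the induction hypothesis and the quasi-shuffle product, it vanishes on $\cZ_j\cZ_{w-j}$ for $0<j<w$. Let $\psi$ and $\psi'$ be the images under $\lambda$ of the parts of length $w$ of $\bar g$ and $\Gamma^\circ$. It suffices to show that $\psi=0$.

By (\ref{special}) we have $Z:=[e_1,\psi]=[e_0+e_1,\psi']$. Let $|W|=w-1$. By (\ref{sym}),
$$
\psi[We_1]-\psi[e_1W]=Z[e_1We_1]=0.
$$
Since $Z[e_iWe_j]=\psi'[We_j]-\psi'[e_iW]$, we also get
$$
\psi[We_0]-\psi[e_0W]=Z[e_1We_0]+Z[e_0We_1]=Z[e_0We_0]+Z[e_1We_1]=0.
$$
So the coefficients of $\psi$ are constant on each cyclic class of words. But $\psi$ is also the image of the part of length $w$ of $\log\bar g$, so it is a sum of commutators. Its coefficients therefore add up to $0$ on each cyclic class, and $\psi=0$.
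\end{proof}

\section{Linear independence}

In this section the $\sigma_u$ are functions on the positive multiples of $p$. Fix $\nu\geq1$. For $f\in\cO_\sigma[1/n]$, Lemma \ref{sum} allows us to define
$$
I(f):=\Big[\sum_{0<l<n,\ p|l}f(l)\Big]_\nu,\qquad
\phi_f(t):=I\Big(\frac{f}{t-n}\Big)=\sum_{j\geq0}I(n^jf)\,t^{-j-1}.
$$
By Lemma \ref{denom}, Proposition \ref{closed} and Theorem \ref{thmP},
\begin{equation}\label{moments}
I(n^j\sigma_u)\in\cP_{\leq w(u)+\nu}.
\end{equation}
For $f\in\cO_\sigma$ we have $I(\delta f)=[f]_\nu$. Applying this to $f/(t+p-n)$ gives
\begin{equation}\label{shift}
\phi_{f^+}(t)=(\phi_f+\kappa_f)(t+p),\qquad\kappa_f(t):=\sum_{i=0}^\nu[f]_{\nu-i}\,t^{-i-1}.
\end{equation}

We first describe the series $\phi_{\sigma_u}$. Let $\cK:=\Q(t)$ and $\cL:=\Q((1/t))$. We use the notation $f^+$ and $\delta$ also for the shift $t\mapsto t+p$. The operator $\delta$ is surjective on $\cL[\log t]$ and its kernel consists of the constants; the same holds over $\Q_p$. So we can choose $X_u\in\cL[\log t]$ with
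$$
X_\emptyset=1,\qquad\delta X_{u(s,m)}=(t+m)^{-s}X_u.
$$
Let $\mathsf{a}$ be the letter $(\nu+1,0)$. We will use Hoffman's theorem that, for any order on the letters, the quasi-shuffle algebra is the polynomial ring on the Lyndon words \cite[Theorem 2.6]{H}.

\begin{lemma}\label{indep}
The $X_{\mathsf{a}u}$ of weight $w+1$, for which $u$ does not contain $\mathsf{a}$, are algebraically independent over the field $\cK_w$ generated over $\cK$ by the $X_v$ with $w(v)\leq w$.
\end{lemma}

\begin{proof}
The $X_u$ are linearly independent over $\cK$, by the argument of \cite[Proposition 2.0.3]{U2}. Namely, take a relation $\sum c_uX_u=0$ whose maximal length $k$ is minimal, with as few terms of length $k$ as possible, one of them with coefficient $1$. Applying $\delta$ must give the trivial relation. So the $c_u$ of length $k$ are constant, and $\delta c_v=-\sum c_{v(s,m)}(t+m)^{-s}$ for $v$ of length $k-1$. For some $v$ the right hand side is non-zero, and then it has exactly one pole in some class modulo $p\Z$. This is impossible for the difference $\delta c_v$ of a rational function.

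If $m\neq m'$, the partial fractions of $(t+m)^{-s}(t+m')^{-s'}$ have order less than $s+s'$. So the product rule for $\delta$ shows by induction that $X_uX_v-X_{u*v}$ is a combination of $X$'s of weight less than $w(u)+w(v)$. Thus the graded ring of $\sum\cK X_u$ for the weight filtration is the quasi-shuffle algebra over $\cK$. By Hoffman's theorem the $X_l$, for Lyndon words $l$, are algebraically independent, and $X_v$ is a polynomial in those of weight at most $w(v)$. If $\mathsf{a}$ is taken as the smallest letter, the words $\mathsf{a}u$ in the statement are Lyndon words.
\end{proof}

\begin{lemma}\label{top}
The series $\hat\phi_u:=\phi_{\sigma_u}+\kappa_{\sigma_u}$ is a $\Q_p$-linear combination of $X$'s of weight at most $w(u)+\nu+1$. If $u$ is empty or admissible, its part of weight $w(u)+\nu+1$ is $-X_{\mathsf{a}u}$.
\end{lemma}

\begin{proof}
By (\ref{step}) and (\ref{shift}) we have $\delta\hat\phi_u=\sum_{u=vv',\,v'\neq\emptyset}\rho_{v'}(t)\hat\phi_v+R_u$, where
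$$
R_u=\sum_{u=vv'}\Big(I\Big(\frac{\rho_{v'}(n)-\rho_{v'}(t)}{t-n}\,\sigma_v\Big)-\rho_{v'}(t)\kappa_{\sigma_v}(t)\Big).
$$
This is a $\Q_p$-linear combination of the $(t+m)^{-s}$ with $1\leq s\leq w(u)+\nu+1$. The largest value of $s$ can occur only if $u$ is empty or is a single letter with residue $0$. We have $R_\emptyset=-t^{-\nu-1}$. If $v'$ has more than one letter, the poles of $\rho_{v'}$ have order less than $w(v')$. Both statements now follow by induction on the length of $u$.
\end{proof}

\begin{definition}
A {\it system} of weight $a$, rank $N\geq1$ and size $N'$ is a column vector $T=(T_1,\ldots,T_{N'})$ of elements of $\cO\cap\sum_{i+j\leq a}\cP_j\cA_i$ with the following properties.

(i) $T^+=MT$, where $M$ is a unipotent upper triangular matrix over $\Q(n)$, $M(\infty)=1$, and the first $N$ columns of $M-1$ vanish.

(ii) Modulo $\Q_p\cA_{<a}$ we have $T_i\equiv0$ for $i>N$ and $T_i\equiv\sigma_{u_i}$ for $i\leq N$. Here $u_1,\ldots,u_N$ are linearly independent $\Q$-linear combinations of admissible indices of weight $a$, in which every letter $(s,0)$ has $s\leq\nu/2$.
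\end{definition}

Let $T$ and $\tilde T$ be two systems. We mark the data of the second with a tilde, and put $w:=a+\tilde a+\nu$. Let $V$ be the $\Q$-span of $1$ and all the numbers $I(n^jT_i\tilde T_l)$. By (\ref{moments}), $V\subseteq\cP_{\leq w}$. Choose a basis $\xi_1=1,\xi_2,\ldots,\xi_D$ of $V$, and extend the dual basis to $\Q$-linear forms $\lambda_1,\ldots,\lambda_D:\Q_p\to\Q$.

The next proposition says that the first coordinates of the moments are independent of their other coordinates. The reason is that the top terms in Lemma \ref{top} have rational coefficients, so that only $\lambda_1$ detects them.

\begin{proposition}\label{zero}
Suppose that $\tilde N\geq2DN'$ and that $k$ is sufficiently large. Let $P_{d,i}\in\Q[n]$, for $d\leq D$ and $i\leq N$, have degree less than $k$ and satisfy
$$
\sum_{d,i}\lambda_dI(n^jP_{d,i}T_i\tilde T_l)=0\qquad(0\leq j<k,\ l\leq\tilde N').
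$$
Then $P_{1,i}=0$ for all $i$.
\end{proposition}

\begin{proof}
The degree of a vector over $\cL$ is the largest exponent of $t$ that occurs in it. Call a matrix {\it mild} if it has the form $1+C_1/t+O(t^{-2})$ with $C_1$ nilpotent. We will use twice the following fact, for a row vector $z\neq0$ and $\mu\in\cL$:
\begin{equation}\label{mild}
z^+C=\mu z\text{ with }C\text{ mild}\quad\Longrightarrow\quad\mu=1+\frac{p\deg z}{t}+O(t^{-2}).
\end{equation}
Indeed, the two leading terms give $\mu=1+\mu_1/t+\cdots$ and $z_0C_1=(\mu_1-p\deg z)z_0$, where $z_0$ is the leading coefficient of $z$.

Let $\Phi$ be the $DN'\times\tilde N'$ matrix over $\cL$ with entries $\lambda_d\phi_{T_i\tilde T_l}$, where $\lambda_d$ is applied to each coefficient. For any polynomial $q$, the series $q\phi_f-\phi_{qf}$ is a polynomial. So (\ref{shift}) and property (i) give
$$
\Phi^+=A\Phi B+R,
$$
where $A=\operatorname{diag}(M,\ldots,M)$, $B$ is the transpose of $\tilde M$, and $R$ has entries in $\cK$. On pairs of row vectors $(P,Q)\in\cL^{DN'}\times\cL^{\tilde N'}$ define
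\begin{gather*}
\tau(P,Q):=(P^+A,\ (Q^+-P^+R)B^{-1}),\\
\pi(P,Q):=P\Phi-Q,\qquad\epsilon(P,Q):=(P_{1,1},\ldots,P_{1,N}).
\end{gather*}
Then $\pi(\tau v)=\pi(v)^+B^{-1}$ and $\epsilon(\tau v)=\epsilon(v)^+$.

Complete the given polynomials by zeros to a vector $P(t)$. Let $Q$ be the polynomial part of $P\Phi$, and put $v:=(P,Q)$; we may assume $v\neq0$. The hypothesis says that $\deg\pi(v)<-k$. Let $\cS$ be the $\cK$-span of the $\tau^iv$ and let $r$ be its dimension. Put $\cS_{\cL}:=\cS\otimes_{\cK}\cL$ and $r':=\dim\pi(\cS_{\cL})$.

{\it Step 1: $r'\leq DN'$.} The vector $\Omega:=v\wedge\tau v\wedge\cdots\wedge\tau^{r-1}v$ is non-zero. Since $r\leq DN'+\tilde N'$, its entries have a common denominator that depends only on $A$, $B$ and $R$. So $\deg\Omega\geq-C_0$, with $C_0$ independent of $k$ and $P$.

Now pass to the coordinates $(P,\pi)$, which does not change degrees. Write $\Omega=\sum\Omega_i$, where $\Omega_i$ consists of the minors with $i$ columns from $\pi$. In these coordinates $\tau$ is block diagonal, and it acts on the space of each $\Omega_i$ through a mild matrix. As $\tau\Omega$ is a multiple of $\Omega$, (\ref{mild}) shows that all the non-zero $\Omega_i$ have the same degree. Completing $r'$ independent columns from $\pi$ to $r$ independent columns shows that $\Omega_{r'}\neq0$. Hence
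$$
-C_0\leq\deg\Omega_{r'}\leq(r-r')k-r'k.
$$
For $k>C_0$ this gives $r'\leq r-r'\leq\dim\ker\pi=DN'$.

{\it Step 2: $\epsilon$ vanishes on $\cS_{\cL}\cap\ker\pi$.} Choose a basis $v_1,\ldots,v_r$ of $\cS$ such that $\epsilon(v_1),\ldots,\epsilon(v_q)$ are independent and $\epsilon(v_i)=0$ for $i>q$. Then $q\leq N$. Put $g_i:=\sum_j\epsilon(v_i)_ju_j$. The words in $u_j*\tilde u_l$ are admissible and do not contain $\mathsf{a}$. Since $\lambda_1(1)=1$ and $\lambda_d(1)=0$ for $d>1$, Lemma \ref{top} gives
$$
\pi(v_i)_l\in-X_{\mathsf{a}(g_i*\tilde u_l)}+\cK_w\qquad(l\leq\tilde N),
$$
where $u\mapsto X_{\mathsf{a}u}$ is extended $\cK_w$-linearly.

Consider this $r\times\tilde N$ matrix. Its rows with $i>q$ have entries in $\cK_w$ and rank at most $DN'$, by Step 1. As $\tilde N-DN'\geq q$, they are annihilated by $q$ independent vectors $c_1,\ldots,c_q\in\cK_w^{\tilde N}$. Put $f_j:=\sum_lc_{j,l}\tilde u_l$. Pairing the first $q$ rows with the $c_j$ gives a square matrix. Its determinant is a polynomial over $\cK_w$ in the independent elements $X_{\mathsf{a}u}$ of Lemma \ref{indep}, and its part of degree $q$ is $\pm\det(X_{\mathsf{a}(g_i*f_j)})$.

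This part is not zero. Indeed, $g_1,\ldots,g_q$ and $f_1,\ldots,f_q$ are two linearly independent families in the quasi-shuffle algebra over $\cK_w$, which is a polynomial ring. So there are $\cK_w$-valued points $z_1,\ldots,z_q$ with $\det(g_i(z_h))\det(f_j(z_h))\neq0$. This product is the value of $\det(X_{\mathsf{a}(g_i*f_j)})$ at $X_{\mathsf{a}u}=\sum_hu(z_h)$. Therefore no linear relation among the $\pi(v_i)$ involves $v_1,\ldots,v_q$, as claimed.

{\it Step 3.} By Step 2, $\epsilon=\eta\circ\pi$ on $\cS_{\cL}$, for a linear map $\eta:\pi(\cS_{\cL})\to\cL^N$. It satisfies $\eta(z^+B^{-1})=\eta(z)^+$. Let $Y$ be the set of vectors of degree at most $0$ in $\pi(\cS_{\cL})$. It is a direct summand of $\Q[[1/t]]^{\tilde N'}$. The operator $z\mapsto t(z^+B^{-1}-z)$ preserves $Y$, and is nilpotent on $Y/t^{-1}Y\subseteq\Q^{\tilde N'}$. So $z\mapsto z^+B^{-1}$ has a mild matrix in a basis of $Y$.

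Apply (\ref{mild}), with $\mu=1$, to the vector of values of a coordinate of $\eta$ on this basis. That vector is zero or has degree $0$. Thus $\eta(Y)\subseteq\Q[[1/t]]^N$. Since $\pi(v)\in t^{-1}Y$, the polynomial vector $\epsilon(v)$ has negative degree. So it is zero.
\end{proof}

\begin{proposition}\label{criterion}
There is an absolute constant $c>0$ such that
$$
\dim V\geq\min\Big(\frac{\tilde N}{2N'},\ \frac{cN}{w}\Big).
$$
\end{proposition}

\begin{proof}
We may assume $\tilde N\geq2DN'$. Let $k$ be large; $C$ will denote absolute constants. Put $b_j(n):=\binom{n/p}{j}$. Let $H$ be the matrix with entries $I(b_jb_{j'}T_i\tilde T_l)$, with rows $(l,j)$ and columns $(i,j')$, where $l\leq\tilde N'$, $i\leq N$ and $j,j'<k$. Put $H_d:=\lambda_d(H)$, so that $H=\sum\xi_dH_d$.

We first bound the denominators. The coefficients of $b_jb_{j'}$ in the basis $(b_i)$ are integers of size at most $9^k$. The coefficient of $n^i$ in $b_j$ is that of $z^j$ in $p^{-i}\log^i(1+z)/i!$, so it lies in $(i!\,\mathfrak{d}_j^i)^{-1}\Z\cap[-1,1]$. Apply Lemma \ref{denom} with $K=2k$. It writes the entries of $H$ as rational combinations of finitely many numbers that do not depend on $k$. It follows that, for some positive integer $\mathfrak{d}$, all the $\mathfrak{d}H_d$ have integer entries of absolute value at most $p^{Cwk}$.

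Next, expanding $b_{j'}T_i$ in powers of $n$ gives $H=\sum_{h\geq0}H^{(h)}$, where $H^{(h)}$ has the entries $I(n^hb_j\tilde T_l)\,[b_{j'}T_i]_h$. Each $H^{(h)}$ has rank at most one. By (\ref{bern}), $|I(n^h)|=O(p^{-h})$. On the disc of radius $p^{-1/2}$ the $T_i$ and $\tilde T_l$ are bounded, and $|b_j|\leq p^{2j}$. So the entries of $H^{(h)}$ have p-adic absolute value at most $p^{Ck-h/2}$.

Among the columns of $H_2,\ldots,H_D$ choose a basis of their span. By Proposition \ref{zero}, these columns and the $Nk$ columns of $H_1$ are linearly independent. Multiply them by $\mathfrak{d}$ and take a non-zero maximal minor $\Delta$. It is an integer and the minor has order at most $DNk$, so
$$
|\Delta|_\infty\leq p^{CwDNk^2}.
$$
Replacing $H_1$ with $H$ is a column operation, so it does not change $\Delta$. Now expand $\Delta$ multilinearly in these $Nk$ columns. A term is zero unless its columns come from $H^{(h)}$ with distinct $h$. Hence
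$$
|\Delta|_p\leq p^{CNk^2-Nk(Nk-1)/4}.
$$
Since $|\Delta|_\infty|\Delta|_p\geq1$, letting $k\to\infty$ gives $N/4\leq C+CwD$.
\end{proof}

\begin{theorem}\label{thmsize}
There are absolute constants $c>0$ and $w_0$ such that, for every prime $p$ and every $w\geq5$,
$$
\dim\cP_w\geq c\,w^{-3}(p+1)^{w/3-3}.
$$
For $w\geq w_0$ the inclusion $\cZ_w\subseteq\cP_w$ is strict, and $\cP_w$ is not even contained in $\cZ_{\leq w\log(p+1)}$.
\end{theorem}

\begin{proof}
Given $w\geq1$, let $\nu$ be the least even integer with $(p+1)^{\nu/2}\geq2w$. For $1\leq a\leq w$ we form a system of weight $a$. Its first entries are the $\Sigma[W_u]$, for $u$ admissible of weight $a$ with all $s_i\leq\nu/2$. The other entries, listed by decreasing $|W|$, are the $\xi\Sigma[W]$, where $|W|<a$ and $\xi$ runs through a basis of $\cP_j$ for each $j\leq a-|W|$.

By Lemma \ref{lead} and Theorem \ref{thmP}, these functions lie in the required space and satisfy (ii). By (\ref{rec}), on each class modulo $p$ the difference $\Sigma[W](n+1)-\Sigma[W](n)$ is a sum of terms $n^{-i}\xi\,\Sigma[W'](n)$ with $i\geq1$, $\xi\in\cP_j$ and $j+|W'|<|W|$. Composing $p$ such steps gives (i).

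The words $W_u$ above are the words of length $a$ that end with some $y_j\neq y_0$ and have no factor $x^{\nu/2}$. Also $\dim\cP_j\leq(p+1)^j$. Therefore
$$
N\geq(p-1)(p+1)^{a-1}\Big(1-\frac{a}{(p+1)^{\nu/2}}\Big)\geq\frac{(p+1)^a}{6},\qquad N'\leq2(a+1)(p+1)^a.
$$
Let $a:=\lfloor(w-\nu)/3\rfloor$. Proposition \ref{criterion}, for the systems of weights $a$ and $\tilde a=2a$, gives $\dim\cP_{\leq w}\geq c(p+1)^a/w$. If $a\leq0$ this holds trivially. Since $(p+1)^\nu<4w^2(p+1)^2$, we obtain, after decreasing $c$,
$$
\dim\cP_{\leq w}\geq c\,w^{-2}(p+1)^{(w-4)/3}.
$$

By (\ref{beta}) and Proposition \ref{closed}, $\cP_j\neq0$ for odd $j\geq3$. Taking products, $\cP_j\neq0$ for all $j\geq5$. So every $\cP_i$ with $i\leq w-5$ embeds in $\cP_w$ by multiplication, and
\begin{equation}\label{hom}
\dim\cP_w\geq w^{-1}\dim\cP_{\leq w-5}.
\end{equation}
This proves the bound. Finally, by (\ref{upper}) the dimension of $\cZ_{\leq w\log(p+1)}$ is $O((p+1)^{w\log\theta})$, and $\log\theta<0.29<1/3$.
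\end{proof}

\section{2-adic multi-zeta values}

Let $p=2$ and $\nu=1$. We will construct systems for which the space $V$ of \textsection 4 lies in $\cZ$. We need two properties of Coleman functions on basic wide open sets \cite[\textsection 5]{C}, \cite[\textsection 2]{CdS}. They pull back to Coleman functions under rigid analytic maps, and a Coleman function that vanishes on a non-empty open subset is zero. Note that $\fr(\sigma(s))=\sigma(s;1)$, so that $\beta_s\in\cZ_{s+1}$ by Lemma \ref{levelone}.

\begin{lemma}\label{binom}
We have $\binom{2k}{k}/\binom{4k}{2k}=(-1)^k\chi(k)$, where $\chi=\sum\chi_ik^i$ converges on a disc of radius greater than $1$, $\chi_0=1$ and $\chi_i\in\cZ_i$.
\end{lemma}

\begin{proof}
Let $\Pi(k):=\prod_{0\leq j<k}(2j+1)$. The quotient equals $\Pi(k)^2/\Pi(2k)$, which is congruent to $(-1)^k$ modulo $4$. By (\ref{bern}), $\log\Pi(k)$ is a power series without constant term that converges for $|k|<2$. For $i\geq2$ its $i$-th coefficient is $(-1)^i2^{i-1}\beta_{i-1}/(i(i-1))$. Hence
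$$
\log\chi(k)=\sum_{i\geq2}(-1)^i\,\frac{(2-2^i)2^{i-1}}{i(i-1)}\,\beta_{i-1}k^i.
$$
As $\beta_1\in2\Z_2$ by (\ref{beta}), all these coefficients lie in $4\Z_2$. So the exponential converges on a disc of radius greater than $1$.
\end{proof}

\begin{proposition}\label{central}
If all the entries of $\ur$ are $1$ or $2$, then
$$
c_{\ur}:=\sum_{k\geq1}\frac{4^k\,\sigma(\ur)(k)}{k^2\binom{2k}{k}}\in\cZ_{w(\ur)+2}.
$$
\end{proposition}

\begin{proof}
We use induction on $w:=w(\ur)+2$. Let
$$
F_{\ur}(v):=\sum_{k\geq1}\frac{\sigma(\ur)(k)}{k^2\binom{2k}{k}}\,v^k,\qquad v=v(z):=\frac{(1+z)^2}{z}.
$$
The series converges for $|v|<1$. So it is an analytic function of $z$ on $|z-1|<1$, with value $c_{\ur}$ at $z=1$. We will continue it to $z=0$ and compute its constant term there in two ways.

{\it Step 1.} Put $\partial:=v\,d/dv$ and $D:=z\,d/dz$. Then
$$
\partial=\frac{z+1}{z-1}D,\qquad-D^2=v^{-1}(4\partial^2-2\partial)-\partial^2.
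$$
Comparing coefficients gives
$$
-D^2F_\emptyset=1,\qquad-D^2F_{(\ur',1)}=\frac{z+1}{z-1}DF_{\ur'},\qquad-D^2F_{(\ur',2)}=F_{\ur'}.
$$
Also $DF_{\ur}$ vanishes at $z=1$, and $\frac{z+1}{z-1}\omega_0=2\omega_1-\omega_0$. By induction, $F_{\ur}-c_{\ur}$ is a combination of iterated integrals of $\omega_0,\omega_1$ from $1$ to $z$, of lengths $j\geq1$, with coefficients in $\cZ_{w-j}$. So $F_{\ur}$ extends to a Coleman function.

Near $0$ this function is a polynomial in $\log z$ with analytic coefficients. Evaluating these coefficients at $0$ gives a polynomial $P_{\ur}(\ell)$ in $\ell=\log z$. The regularized integrals of length $j$ from $1$ to $0$ lie in $\cZ_j$ \cite{F1}, \cite[Theorem 2.8]{F2}. Therefore
\begin{equation}\label{const}
P_{\ur}(0)\in c_{\ur}+\cZ_w,\qquad P_{\ur}^{(i)}(0)\in\cZ_{w-i}\quad(i\geq1).
\end{equation}

{\it Step 2.} For $\ut\leq\ur$ put $\psi_{\ut}(k):=2^{-w(\ut)-2}\chi(k)f_{\ur,\ut}(2k)=\sum_i\psi_{\ut,i}k^i$. By Lemmas \ref{levelone} and \ref{binom}, these series converge on $|k|\leq R$ for some $1<R<2$, and
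$$
\psi_{\ut,i}\in\cZ_{w(\ur)-w(\ut)+i},\qquad\psi_{\ur,0}=2^{-w}.
$$
The same lemmas give, for $|v|<1$,
\begin{equation}\label{frob}
\tfrac12\big(F_{\ur}(v)+F_{\ur}(-v)\big)=\sum_{\ut\leq\ur}\big(\psi_{\ut}(\partial)F_{\ut}\big)(-v^2).
\end{equation}
We claim that both sides are Coleman functions of $z$.

Put $y:=1/(z-1)$ and let $U_R$ be the disc $|y|\leq R$. Consider the free module over the rigid functions on $U_R$ whose basis consists of $1$ and the iterated integrals from $1$ of length at most $w$. Give it the supremum norm of the coefficients. On functions, $\partial=-(1+2y)(1+y)\,y\,d/dy$. On an iterated integral, $\partial$ removes the outer form and multiplies by $1+2y$ or by $(1+2y)(1+y)$. So $\partial$ has norm at most $R$, and $\psi_{\ut}(\partial)F_{\ut}$ converges in this module. It is thus a Coleman function, and its polynomial at $z=0$ is $\psi_{\ut}(-d/d\ell)P_{\ut}$.

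It remains to lift $v\mapsto-v$ and $v\mapsto-v^2$ to the $z$-line. We have $-v=v(-z)-4$ and $-v^2=v(-z^2)-4v$. So for $i=1,2$ the point $z_i:=-z^i(1+\varepsilon_i)$ satisfies $v(z_i)=-v^i$ if and only if
$$
\varepsilon_i=\frac{1}{1-z^{2i}}\Big(\frac{\varepsilon_i^2}{1+\varepsilon_i}-4z^iv^{i-1}\Big).
$$
For $R'>1$ close to $1$, the functions $1/(1-z^{2i})$ and $z^iv^{i-1}/(1-z^{2i})$ are rigid analytic of norm less than $2$ on $U_{R'}$, and the second vanishes at $0$ and $\infty$. So the right hand side is a contraction of the ball $\|\varepsilon_i\|\leq1/2$, and its fixed point vanishes at $0$ and $\infty$. If also $R'^2\leq R$, then $|z_i-1|=|z-1|^i$ on $U_{R'}$, so $z_i$ maps $U_{R'}$ to $U_R$. This proves the claim.

The two sides of (\ref{frob}) agree on the annulus $1/R'<|z-1|<1$, and hence also near $z=0$. As $\log z_i=i\log z+\log(1+\varepsilon_i)$, the constant terms give
$$
P_{\ur}(0)=\sum_{\ut\leq\ur}\sum_i(-1)^i\psi_{\ut,i}P_{\ut}^{(i)}(0).
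$$
By (\ref{const}) and the induction hypothesis, every term on the right other than $2^{-w}P_{\ur}(0)$ lies in $\cZ_w$. So $P_{\ur}(0)\in\cZ_w$, and then $c_{\ur}\in\cZ_w$ by (\ref{const}).
\end{proof}

The next statement is the analogue of Murakami's theorem that we need. The functions $\sigma(\us;\underline{1})$ are analytic. For $\us\neq\emptyset$ they vanish at $0$, as they take the same value at $0$ and at $1$.

\begin{proposition}\label{descent}
If all $s_i\geq2$ then $[\sigma(\us;\underline{1})]_1\in\cZ_{w(\us)+1}$.
\end{proposition}

\begin{proof}
For $F=\sum a_jv^j$ put
$$
\mathcal{M}F(x):=\sum_j\frac{a_j\,j!}{x(x+1)\cdots(x+j)},\qquad JF:=\int_0^v\frac{F\,dv}{1-v},
$$
and, if $a_0=0$, $J_0F:=\int_0^vF\,dv/v$. For polynomials, $\mathcal{M}F$ is the integral of $(1-v)^{x-1}F$ from $0$ to $1$. Hence
$$
\mathcal{M}F(x+1)=\mathcal{M}((1-v)F)(x),\qquad\mathcal{M}JF=x^{-1}\mathcal{M}F
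$$
for polynomials, and so for all $F$, as series in $1/x$. Define
$$
Z_{\us}:=\mathcal{M}\big(v^{-1}J^{s_1-1}J_0J^{s_2-1}J_0\cdots J_0J^{s_k-1}1\big),\qquad Z_\emptyset:=1.
$$
These series converge for $|x|\geq2$. The two rules give
\begin{equation}\label{hurwitz}
Z_{\us}(x)-Z_{\us}(x+1)=x^{-s_1}Z_{(s_2,\ldots,s_k)}(x+1).
\end{equation}
A periodic series in $1/x$ is constant. So differentiating (\ref{hurwitz}) gives, by induction, $Z_{\us}'=-\sum_is_iZ_{(s_1,\ldots,s_i+1,\ldots,s_k)}$.

As all $s_i\geq2$, we have $J^{s_1-1}J_0\cdots J^{s_k-1}1=\sum_j\sigma(\ur)(j)v^j/j$ for some $\ur$ of weight $w(\us)-2$ with entries $1$ and $2$. So $Z_{\us}(1/2)=c_{\ur}\in\cZ_{w(\us)}$, and $Z'_{\us}(1/2)\in\cZ_{w(\us)+1}$. By (\ref{hurwitz}), the analytic function
$$
\sum_{i=0}^k2^{s_1+\cdots+s_i}\,\sigma(s_1,\ldots,s_i;\underline{1})(2x)\,Z_{(s_{i+1},\ldots,s_k)}(x+\tfrac12)
$$
on $|x|\leq1$ is invariant under $x\mapsto x+1$, and so is constant. The vanishing of its derivative at $0$ gives the statement by induction on $k$.
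\end{proof}

Given $a$, consider the sequences $\us$ of odd integers $\geq3$ with $w(\us)\leq a$, including the empty one, listed by decreasing weight. Let $A(t)$ be the matrix with the entry $t^{-s_k}$ in position $(\us,(s_1,\ldots,s_{k-1}))$ and zeros elsewhere. Put $M(t):=(1+A(t))(1-A(t))^{-1}$. Define $T$ by
$$
T(n+2)=M(n+1)T(n),
$$
where $T(0)$ is the unit vector of the empty sequence. Then $T_{\us}=\sum2^j\sigma(\ut;\underline{1})$, where the sum is over the ways of cutting $\us$ into consecutive blocks, $j$ is the number of blocks, and $\ut$ lists the sums of the blocks. Up to a constant, these are the sums of \cite{Ym} with parameter $1/2$, taken over odd integers. For $a\geq5$, $T$ is a system of weight $a$, rank $d_a$ and size $\sum_{j\leq a}d_j$.

\begin{lemma}\label{parity}
For two such systems, $V\subseteq\cZ_{\leq a+\tilde a+1}$.
\end{lemma}

\begin{proof}
Put $F:=T\otimes\tilde T$ and $\hat M:=M\otimes\tilde M$, and let $w_i$ be the weight of the entry $F_i$. Each $F_i$ is a combination of sums $\sigma(\ut;\underline{1})$ of weight $w_i$ with all $t_j\geq2$. Write $f\sim f'$ if $I(f-f')\in\cZ_{\leq a+\tilde a+1}$. By Proposition \ref{descent} and the rule $I(\delta f)=[f]_1$, we have
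$$
(PF_i)^+\sim PF_i\quad\text{for }P\in\Q[n],\qquad(n+1)^{-s}F_i\sim0\quad\text{for }2\leq s\leq a+\tilde a-w_i.
$$
The entry $(i,j)$ of $\hat M(t)$ is a multiple of $t^{w_j-w_i}$, so the second relation also holds for $F_i^+$. We must show that $PF\sim0$ for all $P\in\Q[n]$.

We have $\hat M(t)\hat M(-t)=1$. So $F(-n)$ satisfies the same recursion as $F(n)$, and $F$ is even. By (\ref{bern}), $I(f)=-[f]_1/2$ for odd $f\in\cO$. This settles the case of odd $P$.

The matrix $\hat A:=(\hat M-1)(\hat M+1)^{-1}$ is odd in $t$. Its entry $(i,j)$ is a multiple of $t^{w_j-w_i}$, and is zero unless $w_j<w_i$. We have $\delta F=\hat A(n+1)(F+F^+)$. Given an even $P$, choose an odd polynomial $Q$ with $Q(n+1)-Q(n-1)=P(n)$. Then
$$
PF\sim-Q(n+1)\,\delta F=-(Q\hat A)(n+1)\,(F+F^+).
$$
The matrix $Q\hat A$ is even. So its polar part has no term in $1/t$, and its contribution is $\sim0$. If $P_1$ is the polynomial part, we are left with
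$$
PF\sim-\big(P_1(n+1)+P_1(n-1)\big)F.
$$
The matrix on the right consists of even polynomials and lowers the weight. So $PF_i\sim0$ by induction on $w_i$.
\end{proof}

\begin{theorem}\label{thmtwo}
For $p=2$ there is a constant $c>0$ such that, for all $w\geq5$,
$$
\dim\cZ_w\geq c\,w^{-2}\theta^{w/3}.
$$
\end{theorem}

\begin{proof}
For $a\geq5$ the rank and the size of the system of weight $a$ both lie between positive constant multiples of $\theta^a$. Apply Proposition \ref{criterion} and Lemma \ref{parity} with $\tilde a=2a$. This gives $\dim\cZ_{\leq3a+1}\geq c\,\theta^a/a$. For even $s$, the number $\beta_s$ is a non-zero element of $\cZ_{s+1}$. So $\cZ_j\neq0$ for $j\geq5$, and (\ref{hom}) holds with $\cZ$ in place of $\cP$. The theorem follows.
\end{proof}

\end{document}
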